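# On the Generic Information Ratio of Secret Sharing

Claude

*Autonomous unpublished manuscript*

## Abstract

The information ratio of an access structure on $n$ parties is the smallest possible ratio of share length to secret length, when the secret may be arbitrarily long. Some access structures require a ratio of $\Omega(n/\log n)$, and the worst case is a long-standing open problem. This work settles the order of growth in the *generic* case. We show that almost all access structures have information ratio between $3/2$ and an absolute constant. The best earlier upper bound known to us is polynomial in $n$. We also show that every $k$-slice (or $k$-uniform) access structure has information ratio at most $4$, for all $n$ and $k$, improving the earlier bound of $O(k^2)$. The schemes are linear, with perfect recovery and perfect privacy. They combine interference alignment with a version of Shamir's scheme in which the evaluation points are shift operators.

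## 1 Introduction

In a secret sharing scheme [1, 2], a dealer gives one share to each of $n$ parties. Authorized sets of parties can recover the secret, and all other sets learn nothing about it. The collection of authorized sets is the access structure. Threshold structures need shares no longer than the secret, but the cost of other structures is poorly understood. Csirmaz [3] constructed structures with information ratio $\Omega(n/\log n)$, while the general constructions [4, 5] have exponential ratio.

Two less general questions have guided the study of this gap. The first concerns *$k$-slices*, in which sets of size above $k$ are authorized, sets of size below $k$ are not, and sets of size $k$ are classified arbitrarily. Slices are the building blocks of the construction in [4]. Applebaum and Arkis [6] showed that their information ratio is $O(e^k)$. Applebaum, Beimel, Farràs, Nir and Peter [7] reduced this to $O(k^2)$.

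The second question concerns *almost all* access structures. Beimel and Farràs [8] studied it because random objects are often the hardest ones in complexity theory. Using Korshunov's description of a typical monotone function [9], they obtained shares of $2^{\tilde O(\sqrt n)}$ bits for one-bit secrets, and a polynomial ratio for long secrets. To our knowledge, these are the best previous bounds for the two questions. They leave open whether the ratio has to grow at all.

Our result parallels the work of Yao and Jafar [10] on linear computation broadcast. That problem is hard in general, but the cost of a generic instance stays bounded as the number of users grows. The reason is interference alignment [11]: a span of monomials can be nearly invariant under any number of prescribed multipliers, while another multiplier moves it to a complementary subspace. One step of our construction takes this form, with the subsets of parties in the role of users. Each subset adds an alignment constraint. The constraints lengthen the secret, but do not increase the ratio.

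For example, take $n=1000$ and toss a fair coin for each set of $500$ parties to decide whether it is authorized. Whatever the outcomes, the resulting slice has a scheme whose shares are four times as long as the secret.

Two obstacles have to be overcome. First, each user in [10] has its own independent coefficients, whereas our exponentially many subsets are formed from only $n$ shares. We separate the subsets by evaluating a polynomial at shift operators. Second, a typical access structure is not a slice, because some of its authorized sets are smaller than some of its unauthorized sets. We handle these sets with a degree restriction that limits what each additional party can reveal. Together these steps give the main result: almost all access structures have information ratio $\Theta(1)$.

## 2 Notation

### 2.1 Miscellaneous

We write $[n]=\{1,\dots,n\}$ and identify subsets of $[n]$ with vectors in $\mathbb F_2^n$. Thus $T+U$ is the symmetric difference, $|T+U|$ is the Hamming distance, and $e_i=\{i\}$. The binary entropy function is $h_2$. An event holds asymptotically almost surely (a.a.s.) if its probability tends to $1$ as $n\to\infty$.

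Schemes are built from finite dimensional spaces over $\mathbb F=\mathbb F_p$, where $p>2^n$ is a prime. The dual of a space $E$ is $E^*$.

### 2.2 Polynomials with vector coefficients

The set $E[t]$ consists of the polynomials $f=\sum_l t^lf_l$ with $f_l\in E$. For a linear operator $\tau$ on $E$, put $f(\tau)=\sum_l\tau^lf_l$. Comparing coefficients gives the division formula
$$f=(t-\tau)h+f(\tau),\qquad h_l=\sum_{s>l}\tau^{s-l-1}f_s. \tag{1}$$

Every function from $\{0,1\}^m$ to $E$ is given by a unique multilinear polynomial with coefficients in $E$. Its *degree* is the degree of that polynomial. Only the zero function has negative degree.

## 3 Problem Formulation: Secret Sharing

### 3.1 Schemes and information ratio

An access structure $\Gamma$ is a family of subsets of $[n]$ that is closed under taking supersets, contains $[n]$, and does not contain $\emptyset$. A scheme consists of a uniformly distributed secret and $n$ jointly distributed shares, all on finite alphabets. A set *recovers* the secret if its shares determine it. A set *learns nothing* if its shares are independent of the secret. The scheme realizes $\Gamma$ if every set in $\Gamma$ recovers the secret and every other set learns nothing.

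If the secret has alphabet $\mathcal X_0$ and share $i$ has alphabet $\mathcal X_i$, the ratio of the scheme is
$$\max_{i\in[n]}\frac{\log|\mathcal X_i|}{\log|\mathcal X_0|}.$$
The information ratio $\sigma(\Gamma)$ is the infimum of this quantity over all schemes realizing $\Gamma$.

In a *linear* scheme, the dealer draws a uniform vector from a space $\Omega$, and the secret and shares are linear functions of it. The secret may consist of many symbols; such schemes are also called multi-linear. Let $V_i\subseteq\Omega^*$ be the span of the coordinates of share $i$, and put $V_T=\sum_{i\in T}V_i$. Then $V_T$ is the annihilator of the space $K_T\subseteq\Omega$ on which all shares of $T$ vanish. If the coordinates of the secret span $S$, then $T$ recovers it exactly when $S\subseteq V_T$, and learns nothing exactly when $S\cap V_T=0$.

### 3.2 Generic information ratio

Let $\Gamma_n$ be uniformly distributed over all access structures on $[n]$. In analogy with [10], define
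$$\sigma_u=\inf\{s:\sigma(\Gamma_n)\le s\ \text{a.a.s.}\},\qquad \sigma_l=\sup\{s:\sigma(\Gamma_n)\ge s\ \text{a.a.s.}\},$$
where $\inf\emptyset=\infty$. The question is whether $\sigma_u$ is finite.

## 4 Results: Generic Information Ratio

### 4.1 Slices

**Theorem 1.** *For all $1\le k\le n$, every $k$-slice on $n$ parties is realized by a linear scheme of ratio at most $4$.*

The proof appears in Section 6.

### 4.2 Sparse families

Call a family $\mathcal A$ of subsets of $[n]$ *$K$-sparse* if, for every $U\subseteq[n]$ and every $d\ge1$, at most $K^d$ members of $\mathcal A$ lie at distance $d$ from $U$.

**Theorem 2.** *For integers $K,w\ge1$, put*
$$m=\lceil2(Kw)^{w/2+1}\rceil,\qquad C(K,w)=2^{4^m+1}.$$
*Let $\mathcal A$ be a $K$-sparse family of $r$-subsets of $[n]$, where $r\ge1$. There is a linear scheme of ratio at most $C(K,w)$ such that:*

1. *every member of $\mathcal A$ recovers the secret;*
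2. *every set of size at most $r+w$ that contains no member of $\mathcal A$ learns nothing.*

The proof appears in Section 7.

### 4.3 Almost all access structures

The following theorem is the main result. It is proved in Section 8.

**Theorem 3.** *There is an absolute constant $C$ such that*
$$\tfrac32\le\sigma_l\le\sigma_u\le C.$$
*The upper bound is achieved by linear schemes, with $C=4+C(3000,1)+C(3000,2)$.*

### 4.4 Observations

1. A random access structure is cheaper than the explicit structures of [3] by a factor of $\Omega(n/\log n)$. In particular, no argument that applies to a constant fraction of all access structures can prove an unbounded lower bound on the information ratio.

2. The path structure on four parties, with minimal authorized sets $\{1,2\},\{2,3\},\{3,4\}$, has information ratio $3/2$ [12]. It is a $2$-slice. Hence the supremum of $\sigma$ over all slices lies in $[3/2,4]$.

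3. As in [6, 7], the secrets are very long. The scheme of Theorem 1 shares $2^{2^n+n-2}$ field symbols. Our results give no improvement for short secrets.

4. The constant in Theorem 3 is enormous and has not been optimized. We do not determine $\sigma_u$, or whether $\sigma_l=\sigma_u$.

## 5 Examples

### 5.1 Example 1: What a pair of parties learns

Let $k=2$. The dealer draws three random arrays $f_0,f_1,f_2$, indexed by $\xi\in\mathbb F_2^n$. Party $i$ receives the array
$$s_i(\xi)=f_0(\xi)+i\,f_1(\xi+e_i)+i^2f_2(\xi).$$
For parties $i\ne j$, put $y(\xi)=f_0(\xi)-ij\,f_2(\xi+e_i+e_j)$. Then
$$j\,s_i(\xi+e_i)-i\,s_j(\xi+e_j)=j\,y(\xi+e_i)-i\,y(\xi+e_j).$$
Replacing $\xi$ by $\xi+e_i+e_j$ gives a second equation in the same two values of $y$. Since $i^2\ne j^2$, the pair learns all of $y$.

Each pair of parties therefore couples the positions of $f_0$ with those of $f_2$ by its own matching. Different pairs use disjoint matchings, so they can be treated separately.

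### 5.2 Example 2: Aligning one pair but not another

Let $H$ have basis $1,z_1,z_2,z_1z_2$, where $z_1^2=z_2^2=1$. The subspace $H'=\langle1,z_2\rangle$ satisfies $z_2H'=H'$ and $H'\oplus z_1H'=H$. Correspondingly,
$$H'\cap(1+z_2)H=\langle1+z_2\rangle,\qquad H'\cap(1+z_1)H=0.$$

We will attach subspaces of these two kinds to the positions of $f_0$ and $f_2$. Positions matched by an authorized pair will have a quarter of $H$ in common. Positions matched by an unauthorized pair will have nothing in common. This gap of $1/4$ gives the ratio $4$.

## 6 Proof of Theorem 1

We use three lemmas, which are proved in Appendix A.

The first is the alignment step. It follows the monomial construction of [10, 11], with exponents reduced modulo $2$ to make the alignment exact, as in zigzag codes [13]. Alignment was previously applied to the related problem of conditional disclosure of secrets by Li and Sun [14].

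**Lemma 1.** *For every bipartite graph with parts $X,Y$, there are a space $H$ of dimension $2^{|Y|}$ and subspaces $H_v\subseteq H$, $v\in X\cup Y$, with the following properties.*

*(a) If a vertex set $I$ contains no edge, then $\dim\bigcap_{v\in I}H_v\ge2^{-|I|}\dim H$.*

*(b) If the subgraph induced by $I$ is a perfect matching, then $H$ has a basis such that each $H_v$, $v\in I$, is spanned by a subset of this basis. Moreover, $H_v\cap H_{v'}=0$ for each matched pair $v,v'$.*

The second is interpolation over a module, as used in black-box secret sharing [15].

**Lemma 2.** *Let $g_1,\dots,g_n$ be commuting operators on $E$ whose squares are the identity, and put $\tau_i=i\,g_i$. A polynomial $f\in E[t]$ satisfies $f(\tau_i)=0$ for all $i\in T$ if and only if $f=\prod_{i\in T}(t-\tau_i)\,h$ for some $h\in E[t]$.*

The third is a standard wiretap argument, in the spirit of [16]. It turns a gap in rank into a perfect scheme.

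**Lemma 3.** *Let $V_1,\dots,V_n,D\subseteq\Omega^*$, with $\dim V_i\le v$. Let $0\le b<a\le\dim D$ be integers. There is a linear scheme with a secret of $a-b$ symbols and shares of at most $v$ symbols, in which $T$ recovers the secret if $\dim(V_T\cap D)\ge a$, and learns nothing if $\dim(V_T\cap D)\le b$.*

Let $\Gamma$ be a $k$-slice. Form a bipartite graph on $\math{F}_2^n\times\{0,1\}$ by joining $(\xi,0)$ to $(\eta,1)$ exactly when $\xi+\eta\notin\Gamma$. Apply Lemma 1 to this graph.

Let $E$ be the space of functions from $\mathbb F_2^n$ to $H^*$, and define $(g_ia)(\xi)=a(\xi+e_i)$. These operators satisfy the hypotheses of Lemma 2. Write
$$g_T=\prod_{i\in T}g_i,\qquad \gamma_T=\prod_{i\in T}(-i)\ne0.$$

Let $\Omega$ be the space of polynomials in $E[t]$ of degree at most $k$. Party $i$ receives $f(\tau_i)\in E$. Let $D\subseteq\Omega^*$ consist of the functionals
$$f\mapsto\sum_\xi\Big(\langle\varphi_0(\xi),f_0(\xi)\rangle+\langle\varphi_1(\xi),f_k(\xi)\rangle\Big), \tag{2}$$
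where $\varphi_0(\xi)\in H_{(\xi,0)}$ and $\varphi_1(\xi)\in H_{(\xi,1)}$. By Lemma 1(a), $\dim D\ge\dim E$.

By Lemma 2, $K_T$ consists of the polynomials $f=\prod_{i\in T}(t-\tau_i)h$ with $\deg h\le k-|T|$. When $|T|\le k$, these satisfy
$$f_0=\gamma_Tg_Th_0,\qquad f_k=h_{k-|T|}.$$
There are three cases.

1. If $|T|>k$, then $K_T=0$, so $V_T\supseteq D$.

2. If $|T|<k$, then $(f_0,f_k)$ takes every value in $E^2$ on $K_T$. Hence $V_T\cap D=0$.

3. If $|T|=k$, then (2) vanishes on $K_T$ exactly when $\varphi_1(\xi+T)=-\gamma_T\varphi_0(\xi)$ for all $\xi$. Therefore
$$\dim(V_T\cap D)=\sum_\xi\dim\big(H_{(\xi,0)}\cap H_{(\xi+T,1)}\big).$$
By Lemma 1, this is at least $\frac14\dim E$ if $T\in\Gamma$, and is zero otherwise.

Lemma 3, with $v=\dim E$, $a=\frac14\dim E$ and $b=0$, completes the proof. ∎

## 7 Proof of Theorem 2

We may assume that $\mathcal A$ is nonempty, since otherwise empty shares suffice. We first construct a scheme for a fixed coloring of the parties, and then average over colorings. Random hashing is used for a similar purpose in [17].

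### 7.1 A scheme for one coloring

Fix $c:[n]\to[m]$. Let $d_c(U,A)$ be the number of distinct colors that occur on $U+A$.

**Lemma 4.** *There is a linear scheme of ratio at most $2^{4^m}$ in which every member of $\mathcal A$ recovers the secret, and $U$ learns nothing whenever*
$$d_c(U,A)>|U|-r\quad\text{for all }A\in\mathcal A. \tag{3}$$
*Its secret length does not depend on $c$.*

*Proof.* For $\chi\subseteq[m]$, write $T_\chi=\{i\in T:c(i)\in\chi\}$. Note that $T_{\chi+\chi'}=T_\chi+T_{\chi'}$. The positions are now the elements of $\mathcal P=\mathbb F_2^n\times\mathbb F_2^m$. For each $T$, they are partitioned into the $2^n$ *cubes*
$$Q(T,\xi)=\{(\xi+T_\chi,\chi):\chi\subseteq[m]\},\qquad \xi\in\mathbb F_2^n.$$

**Alignment.** For each nonempty $\delta\subseteq[m]$, define a graph $G_\delta$ on $\mathcal P$. Join $(\xi,\chi)$ to $(\xi',\chi')$ when
$$\chi+\chi'=\delta\quad\text{and}\quad\xi+\xi'\notin\{A_\delta:A\in\mathcal A\}.$$
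The coordinate of $\chi$ indexed by any fixed element of $\delta$ gives a bipartition into equal parts. Let $H^\delta$ and $H^\delta_q$, $q\in\mathcal P$, be the spaces supplied by Lemma 1. Put
$$H=\bigotimes_\delta H^\delta,\qquad H_q=\bigotimes_\delta H_q^\delta.$$
The dimension of $H$ does not depend on $c$.

**Shares.** Let $E$ be the space of functions from $\mathcal P$ to $H^*$. Let $E_l$ consist of those $a\in E$ for which $\chi\mapsto a(\xi,\chi)$ has degree at most $l$, for every $\xi$. Thus $E_l=0$ for $l<0$, and $E_l=E$ for $l\ge m$. Define
$$(g_ia)(\xi,\chi)=(1-\chi_{c(i)})\,a(\xi,\chi)+\chi_{c(i)}\,a(\xi+e_i,\chi).$$
These are commuting involutions, and
$$g_iE_l\subseteq E_{l+1},\qquad (g_Ta)(\xi,\chi)=a(\xi+T_\chi,\chi). \tag{4}$$

Put
$$\Omega_L=\{f\in E[t]:f_l\in E_{L-l}\text{ for all }l\ge0\}.$$
The dealer draws $f$ from $\Omega=\Omega_{r+m-1}$ and gives $f(\tau_i)$ to party $i$, where $\tau_i=i\,g_i$. Since $r\ge1$, the coefficient $f_0$ ranges over all of $E$. Let $D$ consist of the functionals
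$$f\mapsto\sum_{q\in\mathcal P}\langle\varphi(q),f_0(q)\rangle,\qquad \varphi(q)\in H_q. \tag{5}$$

**What a set learns.** By (4), $(t-\tau_i)\Omega_{L-1}\subseteq\Omega_L$. Conversely, if $(t-\tau_i)h\in\Omega_L$, then (1) and (4) give $h\in\Omega_{L-1}$. For a set $T$ of size $r+j$, Lemma 2 therefore yields
$$K_T=\prod_{i\in T}(t-\tau_i)\,\Omega_{m-1-j}.$$
The constant coefficients of these polynomials form the space $g_TE_{m-1-j}$. By (4), this is the space of functions that have degree at most $m-1-j$ in $\chi$ on every cube $Q(T,\xi)$.

Consider the nondegenerate pairing $\sum_\chi(-1)^{|\chi|}P(\chi)P'(\chi)$ on scalar functions on $\{0,1\}^m$. The functions of degree at most $j$ form the annihilator of those of degree at most $m-1-j$. Indeed, the alternating sum of a polynomial of degree below $m$ is zero, and the dimensions of the two spaces add up to $2^m$.

Apply this coordinatewise. The functional (5) belongs to $V_T$ if and only if, for every $\xi$,
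$$\psi_\xi(\chi):=(-1)^{|\chi|}\varphi(\xi+T_\chi,\chi)\quad\text{has degree at most }j. \tag{6}$$

**Recovery.** Let $T=A\in\mathcal A$, so $j=0$. Condition (6) says that each $\psi_\xi$ is constant. Its value can be any element of
$$\bigcap_{q\in Q(A,\xi)}H_q=\bigotimes_\delta\ \bigcap_{q\in Q(A,\xi)}H_q^\delta.$$
By construction, $Q(A,\xi)$ contains no edge of any $G_\delta$. Each cube has $2^m$ points, and there are $2^m-1$ graphs. Lemma 1(a) gives
$$\dim(V_A\cap D)\ge2^n\,2^{-2^m(2^m-1)}\dim H\ge2^{-4^m}\dim E. \tag{7}$$

**Privacy.** Let $T=U$ satisfy (3), and put $j=|U|-r$. We claim that $V_U\cap D=0$. If $j<0$, this follows at once from (6). Otherwise (3) implies $0\le j<m$.

Call $\delta$ *large* if $|\delta|\ge m-j$. For large $\delta$, we have $U_\delta\ne A_\delta$ for every $A\in\mathcal A$, because equality would confine $U+A$ to at most $j$ colors. Hence each cube $Q(U,\xi)$ induces the perfect matching $\chi\leftrightarrow\chi+\delta$ in $G_\delta$.

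Fix $\xi$ and a functional in $V_U\cap D$. For each large $\delta$, take the basis of $H^\delta$ given by Lemma 1(b) for this cube. For the other $\delta$, take any basis. Expand $\psi_\xi$ in the resulting product basis of $H$, and let $P(\chi)$ be one coordinate. Then $P$ is a scalar function of degree at most $j$.

If $P(\chi)\ne0$ and $\delta$ is large, the factor of this basis vector in $H^\delta$ must belong to $H^\delta_{(\xi+U_\chi,\chi)}$. Matched subspaces have no basis vector in common. Consequently,
$$P(\chi)P(\chi+\delta)=0\quad\text{for all }\chi\text{ and all large }\delta.$$

Suppose that $P(\chi)\ne0$ for some $\chi$. Then $P$ vanishes on the Hamming ball of radius $j$ centered at the complement of $\chi$. But a function of degree at most $j$ that vanishes on such a ball is zero. To see this, move the center to the origin and evaluate at the support of a monomial of least degree. This contradiction shows that every coordinate $P$ is zero, and proves the claim.

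By (7), we can now apply Lemma 3 with $v=\dim E$, $a=\lceil2^{-4^m}\dim E\rceil$ and $b=0$. ∎

### 7.2 Averaging over colorings

Let $U$ have size $r+j\le r+w$ and contain no member of $\mathcal A$. If $j\le0$, then (3) holds for every coloring.

Suppose that $j\ge1$. Every $A\in\mathcal A$ satisfies
$$|U+A|=j+2|A\setminus U|\ge j+2.$$
Under a uniformly random coloring, a given set of size $d$ receives at most $j$ colors with probability at most $m^j(j/m)^d$. By sparsity and the choice of $m$,
$$\Pr[(3)\text{ fails}]\le m^j\sum_{d\ge j+2}\Big(\frac{Kj}{m}\Big)^d\le\frac{2(Kj)^{j+2}}{m^2}\le\frac12.$$

Run the schemes of Lemma 4 for all $m^n$ colorings, with independent secrets and independent randomness. Let $D$ be the span of the coordinates of all these secrets. Every $A\in\mathcal A$ has $V_A\supseteq D$. Every $U$ as above has $\dim(V_U\cap D)\le\frac12\dim D$, since this intersection is a direct sum over the colorings. Lemma 3 gives the required scheme, with ratio at most $2\cdot2^{4^m}$. ∎

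## 8 Proof of Theorem 3

For an access structure and an integer $k$, let $\mathcal A$ be its family of authorized $(k-1)$-sets, and $\mathcal B$ its family of unauthorized $(k+1)$-sets. Let $\mathcal K_k$ be the class of access structures in which:

- every set of size at most $k-2$ is unauthorized;
- every set of size at least $k+2$ is authorized;
- $|\mathcal A|,|\mathcal B|\le2^{0.53n}$.

We use the following weak form of Korshunov's theorem. His estimate for the two families is $O(2^{n/2})$.

**Theorem (Korshunov [9]; see also [18]).** *A.a.s., $\Gamma_n\in\mathcal K_{\lfloor n/2\rfloor}\cup\mathcal K_{\lceil n/2\rceil}$.*

It thus suffices to prove both bounds for a uniformly random $\Gamma\in\mathcal K_k$, for each $k\in\{\lfloor n/2\rfloor,\lceil n/2\rceil\}$.

### 8.1 Converse

Condition on $\mathcal A$ and $\mathcal B$. They force the status of at most $2n2^{0.53n}$ sets of size $k$. The remaining $k$-sets are authorized independently, each with probability $1/2$.

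For each $(k-2)$-set $J\subseteq[n]\setminus[4]$, consider the six sets obtained by adding a pair from $[4]$. These groups are disjoint, and $2^{n-o(n)}$ of them contain no forced set. Hence a.a.s. there is a $J$ for which the authorized additions of pairs are exactly $\{1,2\},\{2,3\},\{3,4\}$.

This $J$ is unauthorized. Conditioning any scheme for $\Gamma$ on a value of the shares of $J$ gives a scheme for the path structure on $[4]$, with no larger share alphabets. That structure has information ratio $3/2$ [12]. Therefore $\sigma_l\ge3/2$.

### 8.2 Achievability

The following lemma is proved in Appendix B.

**Lemma 5.** *A.a.s., both $\mathcal A$ and $\overline{\mathcal B}=\{[n]\setminus B:B\in\mathcal B\}$ are $3000$-sparse.*

We also need duality for linear schemes [19], whose short proof we recall. The possible vectors of secret and shares form a linear code $\mathcal C$. A set $T$ recovers the secret exactly when every linear form in the secret equals a linear form in the shares of $T$. Equivalently, every secret value occurs in a word of $\mathcal C^\perp$ whose shares vanish outside $T$. This says that $[n]\setminus T$ learns nothing in the scheme defined by $\mathcal C^\perp$. The same holds with the two codes interchanged, and the two schemes have the same ratio.

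Take the following three schemes.

1. $\Pi_1$ is given by Theorem 2 for $\mathcal A$, with $w=2$. Members of $\mathcal A$ recover its secret. Every set outside $\Gamma$ learns nothing, since it has size at most $k+1$ and contains no member of $\mathcal A$.

2. $\Pi_2$ is given by Theorem 1 for the $k$-slice that agrees with $\Gamma$ on $k$-sets.

3. $\Pi_3$ is the dual of the scheme of Theorem 2 for $\overline{\mathcal B}$, with $w=1$. Members of $\mathcal B$ learn nothing. Every set of size at least $k$ that lies in no member of $\mathcal B$ recovers its secret. If $\mathcal B$ is empty, let $\Pi_3$ give its secret to every party.

Repeat each scheme until the three secret lengths agree. To share $s$, draw a uniform $s'$. With independent randomness, share $s$ using $\Pi_1$, share $s'$ using $\Pi_2$, and share $s-s'$ using $\Pi_3$.

An authorized set of size $k-1$ obtains $s$ from $\Pi_1$. A larger authorized set obtains both $s'$ and $s-s'$.

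An unauthorized set learns nothing from $\Pi_1$. It also learns nothing from $\Pi_2$ if its size is at most $k$, and nothing from $\Pi_3$ if its size is $k+1$. In either case, the distribution of its shares depends on only one of $s'$ and $s-s'$. Each of these alone is independent of $s$.

The total ratio is at most $C(3000,2)+4+C(3000,1)$. ∎

## 9 Conclusion

For sufficiently long secrets, the overhead of secret sharing is bounded independently of the number of parties, both for every slice and for almost every access structure. The exact constants remain open. So do the extension of Theorem 2 to families that are not sparse, and the shortest secret length at which a constant ratio is possible. The worst-case problem is not resolved here, but its hard instances form a vanishing fraction of all access structures.

## Appendix A: Proofs of Lemmas 1–3

### A.1 Proof of Lemma 1

Let $H=\mathbb F[z_y:y\in Y]/(z_y^2-1:y\in Y)$. Its monomials form a basis, and also a group of order $2^{|Y|}$. Call a monomial *even for $x$* if its total degree in the variables indexed by the neighbors of $x$ is even.

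For $x\in X$, let $H_x$ be the span of the monomials that are even for $x$. Then $z_yH_x=H_x$ for every non-neighbor $y$, and $H_x\oplus z_yH_x=H$ for every neighbor $y$. For $y\in Y$, let $H_y=(1+z_y)H$, which has dimension $\frac12\dim H$.

(a) The monomials that are even for every $x\in I\cap X$ form a subgroup $M$ of index at most $2^{|I\cap X|}$. Since $I$ contains no edge, $M$ contains the subgroup $M'$ generated by the $z_y$ with $y\in I\cap Y$. Let $\mu$ range over representatives of $M/M'$. The elements
$$\mu\prod_{y\in I\cap Y}(1+z_y)$$
have disjoint supports and lie in every $H_v$, $v\in I$. There are at least $2^{-|I|}\dim H$ of them.

(b) Let the matching be $(x_1,y_1),\dots,(x_s,y_s)$, and let $M$ be the group of monomials that are even for all $x_l$. The variable $z_{y_l}$ is odd for $x_l$ and even for every other $x_{l'}$. Thus each monomial is uniquely a product of an element of $M$ and some of the $z_{y_l}$. It follows that
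$$\mu\prod_{l\in B}(1+z_{y_l}),\qquad \mu\in M,\quad B\subseteq[s],$$
is a basis of $H$. The elements with $l\notin B$ lie in $H_{x_l}$, and those with $l\in B$ lie in $H_{y_l}$. Both subspaces have dimension $\frac12\dim H$, so these elements span them. ∎

### A.2 Proof of Lemma 2

For $i\ne j$, we have $(\tau_j-\tau_i)(\tau_j+\tau_i)=j^2-i^2\ne0$ in $\mathbb F$. Thus $\tau_j-\tau_i$ is invertible.

By (1), $f(\tau_i)=0$ exactly when $f=(t-\tau_i)h$ for some $h$. In that case commutativity gives $f(\tau_j)=(\tau_j-\tau_i)h(\tau_j)$. Hence $f(\tau_j)=0$ exactly when $h(\tau_j)=0$. The lemma follows by induction on $|T|$. ∎

### A.3 Proof of Lemma 3

Put $N=\dim D$. We construct a chain $0=P_0\subset P_1\subset\dots\subset P_N=D$ by adding one vector at a time. Choose the next vector outside all those subspaces $(V_T\cap D)+P_l$ that are proper in $D$. This is possible because there are at most $2^n<p$ of them. For all $T$ and $l$,
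$$\dim\big((V_T\cap D)+P_l\big)=\min\{N,\dim(V_T\cap D)+l\}.$$

Put $P=P_{N-a}$ and $P'=P_{N-b}$. Restrict the dealer's vector to the annihilator of $P$, whose dual is $\Omega^*/P$. Take a basis of $P'/P$ as the coordinates of the secret.

If $\dim(V_T\cap D)\ge a$, then $V_T+P\supseteq D\supseteq P'$, so $T$ recovers the secret. If $\dim(V_T\cap D)\le b$, then $V_T\cap P'=0$. Hence $(V_T+P)\cap P'=P$, and $T$ learns nothing. ∎

## Appendix B: Proof of Lemma 5

The dual structure $\{T:[n]\setminus T\notin\Gamma\}$ is uniform in $\mathcal K_{n-k}$, and its authorized $(n-k-1)$-sets form $\overline{\mathcal B}$. So it suffices to treat $\mathcal A$. We use a simple form of Sapozhenko's container argument [20].

Call two $(k-1)$-sets *linked* if they are at distance $2$. For a family $\mathcal S$ of $(k-1)$-sets, let $\nabla\mathcal S$ be the family of $k$-sets that contain a member of $\mathcal S$. Each $(k-1)$-set lies in $\nu=n-k+1$ sets of size $k$, and $\nu\ge\max\{k,n/2\}$.

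**Switching.** Suppose that $\mathcal S$ is a union of components of $\mathcal A$ under linking. Make the members of $\mathcal S$ unauthorized, and assign an arbitrary status to each member of $\nabla\mathcal S$. The result is in $\mathcal K_k$, because $\nabla\mathcal S$ is disjoint from $\nabla(\mathcal A\setminus\mathcal S)$. Given $\mathcal S$, the result determines both the original structure and the assignment. Hence
$$\Pr[\mathcal S\text{ is a union of components of }\mathcal A]\le2^{-|\nabla\mathcal S|}. \tag{8}$$

**Counting.** Fix distinct $(k-1)$-sets $A_1,\dots,A_{40}$. We count the families $\mathcal S$ that contain these sets, have one of them in each component, and satisfy $|\mathcal S|\le2^{0.53n}$ and $|\nabla\mathcal S|=u$. Two distinct $(k-1)$-sets lie in at most one common $k$-set. Therefore
$$u\ge40\nu-\tbinom{40}{2}\ge20n-780.$$

Lovász's form of the Kruskal–Katona theorem [21] states that a family of $\binom x\nu$ sets of size $\nu$, with $x\ge\nu$ real, has at least $\binom x{\nu-1}$ distinct subsets of size $\nu-1$. Apply it to the complements of the members of $\mathcal S$. Since $\frac43h_2(\frac14)>1.08$, for large $n$ we have
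$$\binom{4\nu/3-1}{\nu}>2^{0.53n}.$$
Thus $x\le4\nu/3-1$, and $u\ge|\mathcal S|\,\nu/(x-\nu+1)\ge3|\mathcal S|$.

Start with $\mathcal S_0=\{A_1,\dots,A_{40}\}$. While some member of $\mathcal S$ lies in more than $\sqrt n$ sets of size $k$ outside $\nabla\mathcal S_0$, add it to $\mathcal S_0$. At termination, $|\mathcal S_0|\le40+u/\sqrt n$.

Every member of $\mathcal S$ is now within distance $2$ of a member of $\mathcal S_0$. By following paths in $\mathcal S$, we can connect each member of $\mathcal S_0$ to some $A_i$ through $\mathcal S_0$, in steps of distance at most $6$. A traversal of a spanning forest describes $\mathcal S_0$ by at most $2|\mathcal S_0|$ instructions, each with at most $n^7$ possibilities. So there are $2^{o(u)}$ choices of $\mathcal S_0$.

Given $\mathcal S_0$, every member of $\mathcal S$ lies in at least $\nu-\sqrt n$ members of $\nabla\mathcal S_0$. By double counting, at most
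$$\frac{ku}{\nu-\sqrt n}\le(1+o(1))u$$
sets have this property. The family $\mathcal S$ consists of at most $u/3$ of them. For large $n$, uniformly in $u$, the number of possible families is therefore at most
$$2^{(h_2(1/3)+o(1))u}\le2^{0.92u}.$$

**Sparsity.** If $A_1,\dots,A_{40}$ all belong to $\mathcal A$, the union of their components is one of the families just counted. By (8),
$$\Pr[A_1,\dots,A_{40}\in\mathcal A]\le\sum_{u\ge20n-780}2^{-0.08u}=O(2^{-1.6n}).$$

A Hamming ball of radius $n/1000$ has at most $2^{0.012n}$ points. The probability that some such ball contains $40$ members of $\mathcal A$ is thus $O(2^{n+0.48n-1.6n})=o(1)$.

Outside this event, at most $39\le3000^d$ members lie at distance $d$ from any given set, for $1\le d\le n/1000$. For larger $d$, their number is at most $\binom nd\le(en/d)^d\le3000^d$. ∎

## References

[1] A. Shamir, "How to share a secret," *Commun. ACM*, 1979.

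[2] G. R. Blakley, "Safeguarding cryptographic keys," *AFIPS National Computer Conference*, 1979.

[3] L. Csirmaz, "The size of a share must be large," *J. Cryptology*, 1997.

[4] T. Liu and V. Vaikuntanathan, "Breaking the circuit-size barrier in secret sharing," *STOC*, 2018.

[5] B. Applebaum and O. Nir, "Upslices, downslices, and secret-sharing with complexity of $1.5^n$," *CRYPTO*, 2021.

[6] B. Applebaum and B. Arkis, "On the power of amortization in secret sharing: $d$-uniform secret sharing and CDS with constant information rate," *TCC*, 2018.

[7] B. Applebaum, A. Beimel, O. Farràs, O. Nir and N. Peter, "Secret-sharing schemes for general and uniform access structures," *EUROCRYPT*, 2019.

[8] A. Beimel and O. Farràs, "The share size of secret-sharing schemes for almost all access structures and graphs," *TCC*, 2020.

[9] A. D. Korshunov, "On the number of monotone Boolean functions," *Problemy Kibernetiki*, vol. 38, 1981.

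[10] Y. Yao and S. A. Jafar, "On the generic capacity of $K$-user symmetric linear computation broadcast," arXiv, September 2022.

[11] V. R. Cadambe and S. A. Jafar, "Interference alignment and degrees of freedom of the $K$-user interference channel," *IEEE Trans. Inf. Theory*, 2008.

[12] R. M. Capocelli, A. De Santis, L. Gargano and U. Vaccaro, "On the size of shares for secret sharing schemes," *J. Cryptology*, 1993.

[13] I. Tamo, Z. Wang and J. Bruck, "Zigzag codes: MDS array codes with optimal rebuilding," *IEEE Trans. Inf. Theory*, 2013.

[14] Z. Li and H. Sun, "Conditional disclosure of secrets: A noise and signal alignment approach," *IEEE Trans. Commun.*, 2022.

[15] Y. Desmedt and Y. Frankel, "Homomorphic zero-knowledge threshold schemes over any finite abelian group," *SIAM J. Discrete Math.*, 1994.

[16] L. H. Ozarow and A. D. Wyner, "Wire-tap channel II," *AT&T Bell Labs Tech. J.*, 1984.

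[17] B. Applebaum, A. Beimel, O. Nir and N. Peter, "Better secret sharing via robust conditional disclosure of secrets," *STOC*, 2020.

[18] A. D. Korshunov, "Monotone Boolean functions," *Russian Math. Surveys*, vol. 58, 2003.

[19] W.-A. Jackson and K. M. Martin, "Geometric secret sharing schemes and their duals," *Des. Codes Cryptogr.*, 1994.

[20] A. A. Sapozhenko, "On the number of connected subsets with given cardinality of the boundary in bipartite graphs," *Metody Diskret. Analiz.*, 1987.

[21] L. Lovász, *Combinatorial Problems and Exercises*, North-Holland, 1979, Problem 13.31.
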